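\documentclass[reqno,11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Extension domains for curl and divergence]{Two-sided points and a geometric characterization of extension domains for curl and divergence in space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 46E35. Secondary 28A75, 35Q61, 58A12.}

\begin{abstract}
We determine all bounded domains in $\R^3$ from which the spaces $H(\curl)$ and $H(\dv)$ can be extended. Up to a set of capacity zero, they are described by three conditions. The domain and its exterior are John. On both sides, the almost two-sided points have dimension less than one. The first Betti number is finite, and the exterior has no two-sided points. For a regular open domain whose exterior has finitely many components, the same conditions characterize the extension of $H(\curl)$ alone. As an application, we find the closed topological surfaces on which the tangential trace theorem holds.
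\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the shape of extension domains in three-dimensional space. For an open set $U\subset\R^3$, we consider the de Rham complex
\begin{equation}\label{eq:complex}
H^1(U)\xrightarrow{\ \nabla\ }H(\curl,U)\xrightarrow{\ \curl\ }H(\dv,U)\xrightarrow{\ \dv\ }L^2(U).
\end{equation}
Here $H^1=W^{1,2}$. The spaces $H(\curl,U)$ and $H(\dv,U)$ consist of the $L^2$ vector fields whose curl, respectively divergence, is in $L^2$, and they carry the graph norms. We say that $U$ has the \emph{extension property} for one of these spaces if restriction from $\R^3$ to $U$ is surjective. Since these are Hilbert spaces, there is then a bounded linear extension operator.

Lipschitz domains \cite{Stein} and uniform domains \cite{Jones} are $W^{1,p}$-extension domains. In the plane there are also necessary and sufficient geometric conditions. A bounded simply connected planar domain is an $H^1$-extension domain exactly when it is a quasidisk \cite{GLV,Jones}. Curve conditions settle the cases $p>2$ \cite{Shv} and $1<p<2$ \cite{KRZ}. For $p<2$ the boundary may touch itself, and Takanen \cite{Tak} proved that the two-sided points then have Hausdorff dimension less than $2-p$. Garc\'ia-Bravo, Rajala and Takanen \cite{GRT} obtained the corresponding bound $n-p$ for general extension domains in $\R^n$.

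The planar characterizations do not carry over to scalar functions in space. An extension domain in $\R^3$ that is a topological ball can fail to be uniform \cite{Yang06}, and its boundary can have dimension three \cite{GRT2}. For vector fields less is known. On Lipschitz domains there are extension operators and regular decompositions for the whole complex \cite{CM,HLZ,Licht}. Cervera, Ciarlet, Rozanova-Pierrat and Teplyaev \cite{CCRT} develop a trace theory on rough $H^1$-extension domains, and note that the surjectivity of the tangential trace is open for fractal boundaries. We know of no earlier geometric characterization of the $H(\curl)$-extension domains in $\R^3$.

We show that the quasidisk theorem has a counterpart in space once the gradient is replaced by the curl. The metric quantity that decides the matter is a scale-invariant form of the dimension studied in \cite{Tak}.

\begin{definition}\label{def:twosided}
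Let $U\subset\R^3$ be open with compact boundary. For $0<r\le R$, let $\mathcal T_U(r,R)$ be the set of all $x\in\R^3$ such that $B(x,r)$ meets at least two components of $U\cap B(x,R)$. A point is \emph{two-sided} for $U$ if, for some $R$, it belongs to $\mathcal T_U(r,R)$ for all $r\le R$.

The \emph{two-sided dimension} $d(U)$ is the infimum of the numbers $d\ge0$ for which there are $C,R_0>0$ such that every set $\mathcal T_U(r,R)\cap B(x,R)$, with $x\in\R^3$ and $0<r\le R\le R_0$, can be covered by $C(R/r)^d$ balls of radius $r$.

The set $U$ is \emph{John} if there are $c,r_0>0$ such that every point of $U$ is the initial point of a $1$-Lipschitz curve $\gamma\colon[0,r_0]\to U$ with $\dist(\gamma(t),\partial U)\ge ct$.
\end{definition}

For bounded domains this is the usual John condition. If $U$ is John, then $U$ has finitely many components, and only finitely many components of $U\cap B(x,R)$ meet $B(x,R/2)$. Our two-sided points are then those of \cite{Tak}. Their Hausdorff dimension is at most $d(U)$, but $d(U)$ also detects the places where $U$ almost touches itself.

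Throughout, $\Omega$ is a bounded domain, $V=\R^3\setminus\overline\Omega$ is its exterior, and $b_1(\Omega)=\dim H_1(\Omega;\R)$.

\begin{theorem}\label{thm:main}
Let $\Omega\subset\R^3$ be a bounded domain with $\Omega=\operatorname{int}\overline\Omega$. The following are equivalent.
\begin{itemize}
\item[(a)] $\Omega$ is an $H(\curl)$-extension domain, and $V$ has finitely many components.
\item[(b)] $\Omega$ is an extension domain for both $H(\curl)$ and $H(\dv)$.
\item[(c)] All four spaces in \eqref{eq:complex} have bounded linear extension operators from $\Omega$, which commute with $\nabla$, $\curl$ and $\dv$ in a neighbourhood of $\overline\Omega$.
\item[(d)] The following three conditions hold:
\begin{itemize}
\item[(G1)] $\Omega$ and $V$ are John;
\item[(G2)] $d(\Omega)<1$ and $d(V)<1$;
\item[(G3)] $b_1(\Omega)<\infty$, and $V$ has no two-sided points.
\end{itemize}
\end{itemize}
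An arbitrary bounded domain $\Omega\subset\R^3$ satisfies {\rm(b)} if and only if $\Omega'=\operatorname{int}\overline\Omega$ satisfies {\rm(d)} and $\Omega'\setminus\Omega$ has Newtonian capacity zero.
\end{theorem}

The last statement assumes nothing about the topology or the boundary of $\Omega$. The hypothesis on $V$ in (a) plays the role of finite connectivity in the plane. In Section \ref{sec:sharp} we show that $d(\Omega)$ can take every value in $[0,1)$, and that uniformity is neither necessary nor sufficient for (a).

\begin{corollary}\label{cor:cons}
Let $\Omega=\operatorname{int}\overline\Omega$ satisfy one of {\rm(a)--(d)}. Then
\[
H(\curl,\Omega)=\nabla H^1(\Omega)+H^1(\Omega)^3,\qquad
H(\dv,\Omega)=\curl H^1(\Omega)^3+H^1(\Omega)^3 .
\]
The spaces $H_0(\curl,\Omega)\cap H(\dv,\Omega)$ and $H(\curl,\Omega)\cap H_0(\dv,\Omega)$ embed compactly in $L^2(\Omega)^3$, where $H_0$ denotes the closure of the test fields. Moreover, the $L^p$ versions of all spaces in \eqref{eq:complex} extend from $\Omega$ whenever $1<p<3-d(\Omega)$ and $p/(p-1)<3-d(V)$.
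\end{corollary}

Let $\Gamma=\partial\Omega$. The \emph{tangential trace} of $A\in H(\curl,\Omega)$ is the distribution
\[
\tau_\Omega A\colon\ \Psi\mapsto\int_\Omega(A\cdot\curl\Psi-\curl A\cdot\Psi).
\]
It belongs to
\[
H^{-1}_\Gamma(\dv)=\{T\in H^{-1}(\R^3)^3:\ \supp T\subset\Gamma,\ \dv T\in H^{-1}(\R^3)\}.
\]
For smooth $\Gamma$ this is the classical trace space $H^{-1/2}(\dv_\Gamma)$. With this target, the surjectivity problem has the following answer.

\begin{corollary}\label{cor:surface}
Let $\Omega\subset\R^3$ be the bounded domain enclosed by a connected closed topological surface $\Gamma$. The following are equivalent:
\begin{itemize}
\item[(i)] $\Omega$ is an $H(\curl)$-extension domain;
\item[(ii)] $V$ is an $H(\curl)$-extension domain;
\item[(iii)] $\tau_\Omega$ maps $H(\curl,\Omega)$ onto $H^{-1}_\Gamma(\dv)$;
\item[(iv)] {\rm(G1)} and {\rm(G2)} hold.
\end{itemize}
\end{corollary}

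The main difficulty in Theorem \ref{thm:main} is the necessity of (G1). A scalar extension domain may be held together by many very thin passages, and these have to be ruled out. We first prove $d(\Omega)<1$. A set of dimension less than one is missed by most coordinate planes. This lets us cut a surface lying close to $\Omega$ into small patches and push their edges into $\Omega$. A Fredholm argument turns these patches into locally constant test functions on $V$. It follows that $V$ is John and that $d(V)<1$. We then exchange the roles of the two sides.

Pushing cycles into the complement is an idea from V\"ais\"al\"a's metric duality \cite{Vai}. Yang \cite{Yang09} used that theory to prove that the two sides of a surface in $\R^3$ are uniform if both are linearly locally connected. Duality between extension from a domain and from its exterior appears in the plane in \cite{KRZ}. The passage from regular decompositions to commuting extensions follows the scheme used for Lipschitz domains in \cite{Licht}.

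We write $\delta(x)=\dist(x,\Gamma)$, and $M$ is the Hardy--Littlewood maximal operator. The constants $c,C$ depend only on the open sets under consideration, unless indicated otherwise. Radii called $r,R,\rho$ are always smaller than a constant of the same kind.

\section{Upper bound for the two-sided dimension}\label{sec:dim}

In order to use Rellich's theorem on both sides of $\Gamma$, we will place $\Omega$ in a large flat torus $\T$. For an open set $E\subset\T$, let
\[
X(E)=\{u|_E:u\in H^1(\T)\}.
\]
In this section we assume that \emph{$X(E)$ is closed in $H^1(E)$}. This is weaker than the extension property, and it is all that we will know at first about the exterior. By the open mapping theorem, every $u\in X(E)$ has an extension of norm at most $C\|u\|_{H^1(E)}$. Hence $X(E)$ embeds in $L^6(E)$, and compactly in $L^2(E)$. It is stable under composition with Lipschitz functions, under multiplication by them, and under taking minima.

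Let $B$ be an open ball. A \emph{piece in $B$} is a union $P$ of components of $E\cap B$ such that $\chi\one_P\in X(E)$ for every Lipschitz function $\chi$ with compact support in $B$. On $E$ we have $\nabla(\chi\one_P)=\one_P\nabla\chi$. Pieces are stable under complements in $E\cap B$ and finite intersections. Since $X(E)$ is closed, they form a $\sigma$-algebra. There are only countably many components, so the atoms of this $\sigma$-algebra partition $E\cap B$. We call the atoms the \emph{sides in $B$}.

The intersection of a piece with a smaller ball is a piece in that ball. If $X(E)=H^1(E)$, the sides are the components. Furthermore,
\begin{equation}\label{eq:level}
\text{if $\psi\in X(E)$ and $\nabla\psi=0$ on $E\cap B$, then each $\{\psi=t\}\cap B$ is a piece in $B$,}
\end{equation}
because $\chi\,(1-k|\psi-t|)_+\to\chi\one_{\{\psi=t\}}$ in $H^1(E)$ as $k\to\infty$.

The first lemma is the measure density argument of \cite{HKT}, which was applied to components in \cite{GRT}.

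\begin{lemma}\label{lma:density}
If $P$ is a piece in $B(x,r)$ and $x\in\overline P$, then $|P|\ge cr^3$. In particular, at most $C$ sides in $B(x,R)$ meet $B(x,R/2)$.
\end{lemma}

\begin{proof}
The function $m(t)=|P\cap B(x,t)|$ is continuous and positive for $t>0$. Choose $t_0=r/2$ and $t_k\downarrow0$ with $m(t_k)=2^{-k}m(t_0)$. Let $\chi$ be the radial piecewise linear function equal to $1$ on $B(x,t_{k+1})$ and to $0$ outside $B(x,t_k)$. The $L^6$ embedding, applied to $\chi\one_P$, gives
\[
m(t_{k+1})^{1/6}\le C(t_k-t_{k+1})^{-1}m(t_k)^{1/2}.
\]
Thus $t_k-t_{k+1}\le C2^{-k/3}|P|^{1/3}$. Summing over $k$ proves the first claim. The second follows by comparing volumes.
\end{proof}

Let $\mathcal S(r,R)$ be the set of all $y$ such that $B(y,r)$ meets at least two sides in $B(y,R)$. To bound its size, we apply Gehring's lemma to a power of a distance function, as in \cite{KZ}.

\begin{lemma}\label{lma:dimension}
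There is $d<1$ such that every set $\mathcal S(r,R)\cap B(x,R)$, $r\le R$, can be covered by $C(R/r)^d$ balls of radius $r$.
\end{lemma}

\begin{proof}
It suffices to treat $\mathcal S(r,R)\cap B(x,R/100)$ with $r<R/100$. Put $B=B(x,R/2)$. For $y$ in this set we have $B\subset B(y,R)$, so $B(y,r)$ meets two sides in $B$. At most $C$ sides in $B$ meet $B(x,R/4)$. Fix one of them, $P$, such that $P'=(E\cap B)\setminus P$ is nonempty, and put
\[
\omega(y)=\max\{\dist(y,P),\dist(y,P')\}.
\]
This function is $1$-Lipschitz. We need to cover $\{\omega<r\}\cap B(x,R/100)$.

We claim that every ball $B(z,s)\subset B(x,R/10)$ satisfies
\begin{equation}\label{eq:A1}
s^{-3}\int_{B(z,s)}\omega^{-2}\le C\min\Big\{s^{-2},\ \inf_{B(z,s)}\omega^{-2}\Big\}.
\end{equation}
This is clear if $\omega(z)>2s$. Otherwise $\omega\le3s$ on $B(z,s)$. Take a standard cutoff $\chi$ equal to $1$ on $B(z,3s)$ and supported in $B(z,4s)$. Then $\chi\one_P$ has an extension $u$ with $\|\nabla u\|_2^2\le Cs$.

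Suppose that $y\in B(z,s)$ and $\omega(y)<t\le s$. By Lemma \ref{lma:density}, the ball $B(y,2t)$ contains sets of measure at least $ct^3$ on which $u=1$ and $u=0$, respectively. The Poincar\'e inequality gives $M|\nabla u|(y)\ge c/t$. Therefore $\omega^{-1}\le CM|\nabla u|+s^{-1}$ on $B(z,s)$, and the maximal theorem yields \eqref{eq:A1}.

By \eqref{eq:A1}, the function $\omega^{-1}$ satisfies a reverse H\"older inequality with exponent $2$ on all balls in $B(x,R/10)$. Gehring's lemma \cite{Geh} gives $\varepsilon\in(0,1)$, depending only on the constant in \eqref{eq:A1}, such that
\[
\int_{B(x,R/50)}\omega^{-2-\varepsilon}\le CR^{1-\varepsilon}.
\]
If $\omega(y)<r$, then $B(y,r/2)$ contributes at least $cr^{1-\varepsilon}$ to this integral. So an $r$-separated set of such points in $B(x,R/100)$ has at most $C(R/r)^{1-\varepsilon}$ elements.
\end{proof}

\section{Curves and cycles near the boundary}\label{sec:curves}

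In this section $\Omega=\operatorname{int}\overline\Omega$ and $\{E,F\}=\{\Omega,V\}$, so that $\partial E=\partial F=\Gamma$. The first three lemmas are local and hold both in $\R^3$ and in $\T$.

A smooth compactly supported vector field $\alpha$ is called \emph{admissible} for $E$ if $\supp\curl\alpha\subset F$. Let $X\subset H^1_{\rm loc}(E)$ be a linear space that contains the restrictions of all smooth compactly supported functions. We consider the following Poincar\'e lemma with control of supports.
\begin{itemize}
\item[(L)] There are $\Lambda\ge1$ and $\rho_0>0$ with the following property. If $y\in\Gamma$, $\rho\le\rho_0$, and $\alpha$ is admissible and supported in $B(y,\rho)$, then there is $g\in X$ with $\nabla g=\alpha$ on $E$ and $g=0$ on $E\setminus B(y,\Lambda\rho)$.
\end{itemize}
The next lemma is the central step of the paper. It says that a surface running close to $F$ separates $E$, as far as the functions of $X$ can detect.

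\begin{lemma}\label{lma:separation}
Assume {\rm(L)} and $d(F)<1$. For every $\theta\in(0,1)$ there is $\eta\in(0,\theta/100)$ with the following property. Let $W\subset B(x,4R)$ be a union of closed cubes from a grid of mesh $\eta R$. Suppose that every point of $\partial W\cap B(x,3R)$ has distance at most $4\eta R$ from $F$. Then there is $\psi\in X$ such that $\nabla\psi=0$ on $E\cap B(x,R)$, and
\[
\psi(y)=\one_W(y)\quad\text{for all }y\in E\cap B(x,R)\text{ with }\dist(y,\partial W)\ge\theta R.
\]
\end{lemma}

\begin{proof}
We use $R$ as the unit of length and put $\sigma=\theta/(100\Lambda)$.

\medskip\noindent\textsc{Step 1: cutting $\partial W$.}
Fix $d\in(d(F),1)$. The set $T=\mathcal T_F(10\eta,\sigma)\cap B(x,4)$ is covered by $C(\sigma)\eta^{-d}$ balls of radius $10\eta$. It therefore meets at most $C(\sigma)\eta^{-d}$ planes of the grid. For small $\eta$ this is less than $\sigma/\eta-1$. So in each coordinate direction we can select grid planes that miss $T$, with consecutive gaps less than $2\sigma$. They divide space into closed boxes $Q_i$ of diameter less than $4\sigma$. We keep only the boxes that meet $B(x,2)$.

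Regard $\partial W$ as an outward oriented cubical $2$-cycle. Let $S_i$ be the sum of those of its faces which belong to a cube of $W$ contained in $Q_i$. Every edge of the chain $\partial S_i$ lies in $\partial W\cap\partial Q_i$. The chain $\sum_iS_i$ agrees with $\partial W$ in $B(x,2)$, so no edge of its boundary meets $B(x,2)$.

\medskip\noindent\textsc{Step 2: pushing the edges into $F$.}
For each vertex $v$ of an edge of some $\partial S_i$, choose $v'\in F$ with $|v-v'|<5\eta$. Let $e=[v,w]$ be such an edge, with a fixed orientation. We have $v',w'\in B(v,10\eta)$ and $v\notin T$. Hence there is a polygonal path $e'$ from $v'$ to $w'$ in $F\cap B(v,\sigma)$. Choose a polyhedral $2$-chain $h(e)$ in $B(v,\sigma)$ with
\[
\partial h(e)=e+[w,w']-e'-[v,v'].
\]
These choices do not depend on $i$. Extend $h$ linearly and set $S_i'=S_i-h(\partial S_i)$. Since $\partial\partial S_i=0$, the chain $\partial S_i'$ is a combination of the paths $e'$, so it lies in $F$. Also, $\sum_iS_i'=\sum_iS_i-h(\partial\sum_iS_i)$ agrees with $\partial W$ in $B(x,3/2)$.

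\medskip\noindent\textsc{Step 3: the function $\psi$.}
Identify a $2$-chain with the vector measure given by its unit normal times area, counted with multiplicity. By Stokes' theorem, the curl of this measure is supported on the boundary of the chain. The cycle $\partial W$ corresponds to $-\nabla\one_W$.

Let $\phi$ be a mollifier with sufficiently small support, and put $\alpha_i=\phi*S_i'$. Each $\alpha_i$ is admissible, and
\[
\sum_i\alpha_i=-\nabla(\phi*\one_W)\quad\text{in }B(x,1).
\]
A nonzero $\alpha_i$ is supported in a ball of radius $6\sigma$ centred on $\partial W\cap Q_i$, and this ball meets $F$. If the ball lies in $F$, or if $\alpha_i=0$, put $g_i=0$. Otherwise the ball contains a point $y_i\in\Gamma$, and we take $g_i$ from (L) applied to $\alpha_i$ in $B(y_i,12\sigma)$. In all cases $\nabla g_i=\alpha_i$ on $E$. Since $(12\Lambda+6)\sigma<\theta$, the function $g_i$ vanishes at distance at least $\theta$ from $\partial W$. Thus $\psi=\phi*\one_W+\sum_ig_i$ has the required properties.
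\end{proof}

We call $a,b\in E\cap B$ \emph{inseparable in the ball $B$} if $\psi(a)=\psi(b)$ for every $\psi\in X$ with $\nabla\psi=0$ on $E\cap B$. Points in one component of $E\cap B$ are inseparable. In the setting of Section \ref{sec:dim}, with $X=X(E)$, so are points in one side, by \eqref{eq:level}. Inseparability persists when the ball is enlarged.

\begin{lemma}\label{lma:deep}
Assume {\rm(L)} and $d(F)<1$, and let $\theta\in(0,1)$. Suppose that $a,b$ are inseparable in $B(x,R)$ and that $\delta(a),\delta(b)\ge2\theta R$. Then $a$ and $b$ are joined in $E\cap B(x,4R)$ by a curve of length at most $C(\theta)R$ on which $\delta\ge R/C(\theta)$.
\end{lemma}

\begin{proof}
Take $\eta$ from Lemma \ref{lma:separation}. Call a grid cube good if it meets $B(x,3R)$ and its distance from $F$ exceeds $\eta R$. Let $W$ be the component containing $a$ of the union of the good cubes. A point of $\partial W\cap B(x,3R)$ lies in a cube that is not good, so it is within $4\eta R$ of $F$.

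All cubes meeting $B(a,\theta R)$ or $B(b,\theta R)$ are good. If $b\notin W$, the first ball lies in $W$ and the second is disjoint from $W$. Lemma \ref{lma:separation} then gives $\psi$ with $\psi(a)=1$ and $\psi(b)=0$, a contradiction. Hence $b\in W$. A path through the at most $C\eta^{-3}$ cubes of $W$ is the desired curve.
\end{proof}

\begin{lemma}\label{lma:cigar}
Assume {\rm(L)} and $d(F)<1$, and let $E$ be John. Any two points that are inseparable in $B(x,R)$ are joined by a $1$-Lipschitz curve $\gamma\colon[0,l]\to E\cap B(x,8R)$ with $l\le CR$ and $\delta(\gamma(t))\ge c\min\{t,l-t\}$.
\end{lemma}

\begin{proof}
Follow the John curves of the two points for time $R$. The endpoints are inseparable in $B(x,2R)$ and satisfy $\delta\ge cR$. Join them by Lemma \ref{lma:deep}.
\end{proof}

We end this section with a topological fact in $\R^3$. Let $N(x)=1/(4\pi|x|)$. For a rectifiable curve $\gamma$ from $b$ to $a$, let $[\gamma]$ be the vector measure of integration along $\gamma$. Its Biot--Savart field $A_\gamma=\curl(N*[\gamma])$ is locally integrable, and in the sense of distributions
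\begin{equation}\label{eq:BS}
\curl A_\gamma=[\gamma]+\nabla N(\cdot-b)-\nabla N(\cdot-a).
\end{equation}
If $\ell$ is a loop in $V$, then $A_\ell$ is smooth and curl-free near $\overline\Omega$.

\begin{lemma}\label{lma:loops}
Suppose that $V$ has no two-sided points. Let $z$ be a real polygonal $1$-cycle in $\Omega$ such that $\int_zA_\ell=0$ for all polygonal loops $\ell$ in $V$. Then $z=0$ in $H_1(\Omega;\R)$.
\end{lemma}

\begin{proof}
Let $j\in C_c^\infty(\Omega)^3$ be a fine mollification of $[z]$. Then $\int j\cdot A=\int_zA$ for every smooth curl-free field $A$ on $\Omega$. The field $\alpha=\curl(N*j)$ satisfies $\curl\alpha=j$, and $\int_\ell\alpha=\int j\cdot A_\ell=0$ for all loops $\ell$ in $V$. So $\alpha=\nabla g$ on $V$.

Near $y\in\Gamma$ we have $\alpha=\nabla h_y$, and $g-h_y$ is locally constant on $V$ near $y$. Since $y$ is not two-sided, we can normalize $h_y$ and choose $r_y>0$ so that $h_y$ is defined on $B(y,3r_y)$ and equals $g$ on $V\cap B(y,3r_y)$. If $B(y,r_y)$ meets $B(y',r_{y'})$ and $r_{y'}\le r_y$, then $B(y',r_{y'})\subset B(y,3r_y)$. On $B(y',r_{y'})$ the function $h_y-h_{y'}$ is constant, and it is zero because that ball meets $V$. Thus $g$ extends to a potential of $\alpha$ on a neighbourhood of $\overline V$.

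Let $\kappa$ be a smooth function supported in this neighbourhood and equal to $1$ near $\overline V$. Then $\beta=\alpha-\nabla(\kappa g)\in C_c^\infty(\Omega)^3$ and $\curl\beta=j$. So $\int_zA=\int\curl\beta\cdot A=0$ for every smooth curl-free $A$ on $\Omega$. The claim follows from de Rham's theorem.
\end{proof}

\section{Necessity of the geometric conditions}\label{sec:nec}

We place $\Omega$ in the middle of a large fundamental cube of $\T$. Until (G1) and (G2) are proved, $V$ denotes $\T\setminus\overline\Omega$. This affects neither those conditions nor the hypotheses (a) and (b). For an open set $E\subset\T$, put
\[
Y(E)=\{A|_E:A\in H(\curl,\T)\},\qquad Z(E)=\{A\in Y(E):\curl A=0\}.
\]
The next lemma does not require $\Omega=\operatorname{int}\overline\Omega$.

\begin{lemma}\label{lma:closed}
Assume {\rm(a)} or {\rm(b)}. Then $X(\Omega)=H^1(\Omega)$, and $X(V)$ is closed in $H^1(V)$. For $E=\Omega$ and $E=V$, the space $\nabla X(E)$ has finite codimension in $Z(E)$.
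\end{lemma}

\begin{proof}
\textsc{Claim 1}: \emph{If $Y(E)$ is closed in $H(\curl,E)$, then $\nabla X(E)$ is closed and of finite codimension in $Z(E)$.}

The space $Z(E)$ is a Hilbert space in the $L^2$ norm, and there is a bounded linear extension $A\mapsto\widetilde A$ into $H(\curl,\T)$. The Helmholtz decomposition on $\T$ gives $\widetilde A=\nabla u+\Psi$ with $u\in H^1(\T)$ and $\|\Psi\|_{H^1}\le C\|\widetilde A\|_{H(\curl)}$. Thus $KA=\Psi|_E$ defines a compact operator on $Z(E)$. The range of $I-K$ is closed, has finite codimension, and lies in $\nabla X(E)$. This proves the claim.

\medskip\noindent\textsc{Claim 2}: \emph{$X(\Omega)=H^1(\Omega)$ and $|\Gamma|=0$.}

Since $\Omega$ is connected, $X(\Omega)=\{u\in H^1(\Omega):\nabla u\in\nabla X(\Omega)\}$. We have $Y(\Omega)=H(\curl,\Omega)$, so by Claim 1 the space $X(\Omega)$ is closed and of finite codimension in $H^1(\Omega)$. After complexification, the commutative algebra $C^\infty(\T)$ acts on the finite-dimensional annihilator of $X(\Omega)$.

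If the annihilator is nonzero, it contains a common eigenvector $\lambda\ne0$. The characters of $C^\infty(\T)$ are point evaluations, so there is $y\in\T$ with $\lambda(fu)=f(y)\lambda(u)$ for all smooth $f$ and all $u\in H^1(\Omega)$. Let $\chi_\varepsilon=\chi((\cdot-y)/\varepsilon)$, where $\chi\in C_c^\infty$ equals $1$ near $0$. Then
\begin{equation}\label{eq:point}
\|\nabla\chi_\varepsilon\|_2^2=C\varepsilon\to0 .
\end{equation}
So $\lambda(u)=\lambda(\chi_\varepsilon u)\to0$ for every bounded $u\in H^1(\Omega)$. Bounded functions are dense, so $\lambda=0$, a contradiction. Lemma \ref{lma:density} and the Lebesgue density theorem now give $|\Gamma|=0$.

\medskip\noindent\textsc{Claim 3}: \emph{$Y(V)$ is closed.}

Every element of $Y(V)$ has an extension $\Psi\in H(\curl,\T)$ orthogonal to $C_c^\infty(\Omega)^3$. Then $A=\curl\Psi$ satisfies $\curl A=-\Psi$ in $\Omega$, so $A$ and $\Psi$ have the same norm in $H(\curl,\Omega)$. Let $\widetilde A$ be an extension of $A|_\Omega$ of comparable norm. We have
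\[
\int_\T(\widetilde A\cdot\curl\Psi-\curl\widetilde A\cdot\Psi)=0 .
\]
The integral over $\Omega$ equals $\|\Psi\|^2_{H(\curl,\Omega)}$. Estimating the integral over $V$ by the Cauchy--Schwarz inequality gives $\|\Psi\|_{H(\curl,\Omega)}\le C\|\Psi\|_{H(\curl,V)}$. This proves the claim, and so Claim 1 applies to $V$.

\medskip\noindent\textsc{Claim 4}: \emph{$X(V)$ is closed.}

Assume (a). The space $\{u\in H^1(V):\nabla u\in\nabla X(V)\}$ is closed. It is the sum of $X(V)$ and the finite-dimensional space of locally constant functions. So $X(V)$ is an operator range of finite codimension in a Banach space, and is therefore closed.

Assume (b). If $\varphi\in H^1(\T)$ is orthogonal to $C_c^\infty(\Omega)$, then $J=\nabla\varphi$ satisfies $\dv J=\varphi$ in $\Omega$. Extend $J|_\Omega$ to $\widetilde J\in H(\dv,\T)$, and use $\int_\T(\widetilde J\cdot\nabla\varphi+\varphi\dv\widetilde J)=0$ as in Claim 3. We obtain
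\begin{equation}\label{eq:divdual}
\|\varphi\|_{H^1(\Omega)}\le C\|\varphi\|_{H^1(V)},
\end{equation}
which proves the claim.
\end{proof}

For the rest of this section we assume (a) or (b), and $\Omega=\operatorname{int}\overline\Omega$.

\begin{lemma}\label{lma:L}
Property {\rm(L)} holds with $X=X(E)$, both for $E=\Omega$ and for $E=V$.
\end{lemma}

\begin{proof}
Let $\mathcal K=\{u\in X:\nabla u=0\}$. Since $X$ embeds compactly in $L^2(E)$ and continuously in $L^6(E)$, the space $\mathcal K$ is finite-dimensional and
\begin{equation}\label{eq:SP}
\inf_{k\in\mathcal K}\|u-k\|_{L^6(E)}\le C\|\nabla u\|_{L^2(E)}\qquad(u\in X).
\end{equation}
As in \eqref{eq:level}, $\mathcal K$ contains the indicators of the level sets of its elements. So it is spanned by the indicators of a finite partition $E_1,\dots,E_m$ of $E$. The lemma follows from the next two claims.

\medskip\noindent\textsc{Claim 1}: \emph{There is $\Lambda$ such that, for small $\rho$, every $g\in X$ with $\nabla g=0$ outside $B(y,\rho)$ agrees with an element of $\mathcal K$ on $E\setminus B(y,\Lambda\rho)$.}

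Let $\Lambda>6$ and $\Lambda\rho\le1$. Suppose that $g(a)=t\ne g(b)$ for some $a,b\in E_j\setminus B(y,\Lambda\rho)$. Take a standard cutoff $\chi$ equal to $1$ on $B(y,2\rho)$ and supported in $B(y,3\rho)$. The approximation used for \eqref{eq:level} shows that $u=(1-\chi)\one_{\{g=t\}}$ belongs to $X$, and $\|\nabla u\|_2^2\le C\rho$. By Lemma \ref{lma:density} in the balls $B(a,\Lambda\rho/2)$ and $B(b,\Lambda\rho/2)$, both $E_j\cap\{u=1\}$ and $E_j\cap\{u=0\}$ have measure at least $c(\Lambda\rho)^3$. Now \eqref{eq:SP} gives $c\Lambda\rho\le C\rho$, which is false for large $\Lambda$.

\medskip\noindent\textsc{Claim 2}: \emph{There is $\rho_0>0$ such that $\alpha|_E\in\nabla X$ whenever $\alpha$ is admissible and supported in a ball $B(y,\rho_0)$ with $y\in\Gamma$.}

Since $\Gamma$ is compact, it is enough to find such a radius for each fixed $y\in\Gamma$. The admissible fields supported in $B(y,\rho)$ define a subspace of the finite-dimensional space $Z(E)/\nabla X$. This subspace is monotone in $\rho$, so it is constant for $\rho\le\rho(y)$.

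Let $\alpha$ be admissible and supported in $B(y,\rho(y))$. It is curl-free near $y$. After subtracting the gradient of a smooth function, we may assume that $\alpha=0$ on a ball $B_0$ centred at $y$. For each large $k$ there are $g_k\in X$ and an admissible $\alpha_k$, supported in $B(y,2^{-k})$, with $\alpha-\alpha_k=\nabla g_k$ on $E$. By Claim 1, we can successively change the $g_k$ by elements of $\mathcal K$ so that $g_{k+1}=g_k$ outside $B(y,\Lambda2^{-k})$. The limit $g$ satisfies $\nabla g=\alpha$ on $E$. With $\chi_\varepsilon$ as in \eqref{eq:point}, we have $(1-\chi_\varepsilon)g\in X$.

The function $g$ is locally constant on $E\cap B_0$. Let $\zeta$ be Lipschitz with compact support in $B_0$. As before, $\zeta(1-\chi_\varepsilon)\one_{\{g=t\}}\in X$. By \eqref{eq:point}, these functions converge to $\zeta\one_{\{g=t\}}$ in $H^1(E)$. So the level sets of $g$ in $B_0$ are pieces. By Lemma \ref{lma:density}, $g$ takes only finitely many values near $y$. In particular it is bounded there, and \eqref{eq:point} gives $(1-\chi_\varepsilon)g\to g$ in $H^1(E)$. Thus $g\in X$.
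\end{proof}

\begin{lemma}\label{lma:John}
Let $\{E,F\}=\{\Omega,V\}$. If $d(F)<1$, then $E$ is John and $d(E)<1$.
\end{lemma}

\begin{proof}
We use Section \ref{sec:curves} with $X=X(E)$. First we show that $\Gamma$ is porous. Let $\theta$ be small, and take $\eta$ from Lemma \ref{lma:separation}. Suppose that $y\in\Gamma$ and that every point of $B(y,3R)$ is within $4\eta R$ of $F$. Apply Lemma \ref{lma:separation} to the union $W$ of the grid cubes that meet $B(y,2\theta R)$. The piece $P=\{\psi=1\}\cap B(y,R)$ satisfies
\[
E\cap B(y,\theta R)\subset P\subset B(y,4\theta R).
\]
For a small fixed $\theta$ this contradicts Lemma \ref{lma:density}. So $B(y,3R)$ contains a point with $\delta>4\eta R$, and $\Gamma$ is porous.

A porous set has Assouad dimension less than $3$, see \cite{Luu}. Hence $|\{\delta<tR\}\cap B(x,R)|\le Ct^{\varepsilon}R^3$ for some $\varepsilon>0$ and all $t\in(0,1)$. Together with Lemma \ref{lma:density}, this gives $t_0\in(0,1)$ such that, for every $x\in E$, the side in $B(x,R)$ containing $x$ has a point with $\delta\ge t_0R$.

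Let $x\in E$ with $r=\delta(x)$ small, and take $R=2r/t_0$. We obtain a point $x'$ in the same side as $x$ with $\delta(x')\ge2r$. Lemma \ref{lma:deep}, with $\theta=t_0/4$, joins $x$ to $x'$ by a curve of length at most $Cr$ on which $\delta\ge r/C$. Repeat this until $\delta$ exceeds a fixed constant. The successive values of $\delta$ at least double. So the concatenated curve, parametrized by arc length and then kept constant, is a John curve.

Finally, Lemma \ref{lma:cigar} shows that $\mathcal T_E(r,8R)\subset\mathcal S(r,R)$ for $r\le R$. Thus $d(E)<1$ by Lemma \ref{lma:dimension}.
\end{proof}

\begin{proof}[Proof that each of {\rm(a)} and {\rm(b)} implies {\rm(d)}]
Since $X(\Omega)=H^1(\Omega)$, the sides of $\Omega$ are components. Lemma \ref{lma:dimension} gives $d(\Omega)<1$. By Lemma \ref{lma:John} with $E=V$, the exterior is John and $d(V)<1$. By the same lemma with $E=\Omega$, the domain is John. This proves (G1) and (G2), and we return to $\R^3$.

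Suppose that $y$ is two-sided for $V$. Since $V$ is John, for small $R$ there are two components of $V\cap B(y,R)$ with $y$ in their closures. Let $P$ be one of them, and let $P'=(V\cap B(y,R))\setminus P$. By taking limits of John curves, we find $1$-Lipschitz curves $\gamma_1,\gamma_2$ on $[0,R/2]$ that start at $y$, satisfy $\delta(\gamma_i(t))\ge ct$, and lie for $t>0$ in $P$ and $P'$, respectively. Let $a$ and $b$ be their endpoints. Let $\gamma$ run from $b$ to $y$ along $\gamma_2$, and then to $a$ along $\gamma_1$.

For $x\in\Omega$ we have $|x-\gamma_i(t)|\ge\max\{ct,|x-y|-t\}$. Therefore
\[
|A_\gamma(x)|\le C\int_0^\infty\frac{{\rm d}t}{(t+|x-y|)^2}=\frac{C}{|x-y|}.
\]
By \eqref{eq:BS}, $\curl A_\gamma=[\gamma]+H$, where $H$ is smooth away from $a$ and $b$. So $A_\gamma|_\Omega\in H(\curl,\Omega)$, and it has an extension $\widetilde A\in H(\curl,\R^3)$.

The compact set $\Sigma=\overline P\cap\overline{P'}\cap\overline B(y,R/4)$ contains $y$ and lies in $\mathcal T_V(r,R/2)$ for all small $r$. By (G2), $\mathcal H^1(\Sigma)=0$. Choose $\rho<R/4$ so that $\partial B(y,\rho)$ misses $\Sigma$ and $a,b\notin\overline B(y,\rho)$. The set $\Sigma\cap B(y,\rho)$ is compact and has zero length, hence zero capacity. So there are functions $\chi\in C_c^\infty(B(y,\rho))$ equal to $1$ near this set, with $\|\nabla\chi\|_2$ arbitrarily small.

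The compact sets $\overline P\cap\supp\nabla\chi$ and $\overline{P'}\cap\supp\nabla\chi$ are disjoint. Take a smooth $\kappa$ with $0\le\kappa\le1$, equal to $1$ near the first and to $0$ near the second, and put $\alpha=\kappa\nabla\chi$. Then $\curl\alpha$ is supported in $\Omega$, and $\int_\gamma\alpha=\chi(a)-\chi(y)=-1$. It follows that
\[
-1+\int H\cdot\alpha=\int A_\gamma\cdot\curl\alpha=\int\widetilde A\cdot\curl\alpha=\int\curl\widetilde A\cdot\alpha .
\]
Thus $1\le\|\curl\widetilde A-H\|_{L^2(B(y,\rho))}\|\nabla\chi\|_2$, which is a contradiction. So $V$ has no two-sided points.

For loops $\ell$ in $V$, the fields $A_\ell|_\Omega$ belong to $Z(\Omega)$. By Lemma \ref{lma:closed}, they span a finite-dimensional space modulo gradients. By Lemma \ref{lma:loops}, $H_1(\Omega;\R)$ injects into the dual of that space. Hence $b_1(\Omega)<\infty$, and (G3) holds.
\end{proof}

\section{Sufficiency of the geometric conditions}\label{sec:suf}

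In the three lemmas of this section we assume $\Omega=\operatorname{int}\overline\Omega$ and (d), and we work in $\R^3$. Choose cycles $z_k$ that form a basis of $H_1(\Omega;\R)$. By Lemma \ref{lma:loops}, there are loops $\ell_k$ in $V$ such that the fields $A_{\ell_k}$ represent a basis of the first de Rham cohomology of $\Omega$.

\begin{lemma}\label{lma:L2}
Property {\rm(L)} holds with $X=H^1_{\rm loc}(E)$, both for $E=\Omega$ and for $E=V$.
\end{lemma}

\begin{proof}
Let $\alpha$ be admissible for $E$ and supported in $B(y,\rho)$, where $y\in\Gamma$. For small $\rho$, this ball misses all $z_k$ and $\ell_k$. If $E=\Omega$, all periods of $\alpha$ in $E$ therefore vanish. If $E=V$ and $\ell$ is a loop in $V$, then $\int_\ell\alpha=\int A_\ell\cdot\curl\alpha$. Since $\curl\alpha$ is a divergence-free test field in $\Omega$, this number depends only on the de Rham class of $A_\ell$. It is thus a combination of the numbers $\int_{\ell_k}\alpha=0$. In both cases $\alpha=\nabla g$ on $E$.

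Let $c,r_0$ be the John constants, and put $\Lambda=1+1/c$. A John curve starting outside $B(y,\Lambda\rho)$ avoids $B(y,\rho)$. Indeed, it cannot reach that ball before time $\rho/c$, and afterwards $\delta\ge\rho$ on it. The curve ends in $\{\delta\ge cr_0\}$. In each of the finitely many components of $E$, this set lies in a path-connected set at positive distance from $\Gamma$. So for small $\rho$, the function $g$ has a single value outside $B(y,\Lambda\rho)$ on each component of $E$. We subtract these values.
\end{proof}

We use the following criterion from \cite{HKT2}. Let $1<p<\infty$, and suppose that $|E\cap B(x,r)|\ge cr^3$ for $x\in\overline E$ and $r\le1$. If $u,g\in L^p(E)$ satisfy
\begin{equation}\label{eq:Haj}
|u(x)-u(y)|\le|x-y|\,(g(x)+g(y))
\end{equation}
for all $x,y$ outside a null set, then $u$ has an extension in $W^{1,p}(\R^3)$ of norm at most $C(\|u\|_p+\|g\|_p)$. John sets satisfy the density hypothesis.

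\begin{lemma}\label{lma:scalar}
Let $E\in\{\Omega,V\}$ and $1<p<3-d(E)$. Then $E$ has the $W^{1,p}$-extension property.
\end{lemma}

\begin{proof}
Fix $d\in(d(E),3-p)$ and a small $R_0$. For $u\in W^{1,p}(E)$, let $f=(|u|+|\nabla u|)\one_E$, and let $f_s(x)$ be the average of $f$ over $B(x,s)$. Below, $s$ runs over the integer powers of $2$. By including a multiple of $|u|$ in $g$, we need to verify \eqref{eq:Haj} only for Lebesgue points with $0<r=|x-y|<R_0/4$.

Let $R$ be the first of the numbers $2r,4r,\dots$ for which either $x$ and $y$ lie in one component of $E\cap B(x,R)$, or $R>R_0/2$. In the first case, Lemmas \ref{lma:L2} and \ref{lma:cigar} provide a curve from $x$ to $y$. We chain the Poincar\'e inequality over Whitney balls along this curve. In the second case we chain along the two John curves, and bound the averages of $u$ over the terminal balls by $f$. Either way, $|u(x)-u(y)|$ is bounded by a constant times the sum of $\int_{B(w,CR)}f(z)|w-z|^{-2}\,{\rm d}z$ over $w\in\{x,y\}$. Hence, for some $C_1\ge1$,
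\begin{equation}\label{eq:chain}
|u(x)-u(y)|\le C\sum_{s\le C_1R}s\,(f_s(x)+f_s(y)).
\end{equation}

Choose $m_0$ with $2^{m_0}\ge8C_1$. The terms with $s<2^{m_0}r$ contribute at most $Cr(Mf(x)+Mf(y))$. For any other term, $2^mr\le s<2^{m+1}r$ with some $m\ge m_0$. Then $R\ge8r$, and the minimality of $R$ gives
\[
x,y\in\mathcal T_E(2r,R/4)\subset\mathcal T_E\big(2^{1-m}s,\,s/(4C_1)\big).
\]
Let $T_{m,s}$ be the open $2^{-m}s$-neighbourhood of the last set. We conclude that \eqref{eq:Haj} holds with
\[
g=C\Big(|u|+Mf+\sum_{m\ge m_0}2^mg_m\Big),\qquad g_m=\sup_{s\le C_1R_0}f_s\one_{T_{m,s}}.
\]

If $Q$ is a dyadic cube of side $s\le C_1R_0$, then $|T_{m,s}\cap Q|\le C2^{-m(3-d)}|Q|$. The intersection is empty unless $\dist(Q,\Gamma)\le Cs$. For each such cube, the John condition gives a ball $B_Q$ within distance $Cs$ of $Q$, whose radius and distance from $\Gamma$ are both comparable to $s$. These balls have bounded overlap, also across different scales. On $Q$ we have $f_s\le C\inf_{B_Q}Mf$. Therefore
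\[
\|g_m\|_p^p\le C2^{-m(3-d)}\sum_Q\int_{B_Q}(Mf)^p\le C2^{-m(3-d)}\|f\|_p^p .
\]
Since $p<3-d$, we obtain $\|g\|_p\le C\|f\|_p$.
\end{proof}

Let $V_0$ be the unbounded component of $V$, and let $V_1,\dots,V_n$ be the others. Their closures are disjoint, because a common point would be two-sided. For $i\ge1$, choose $x_i\in V_i$ and $\kappa_i\in C_c^\infty(\R^3)$ equal to $1$ near $\overline{V_i}$ and to $0$ near the other closures. Then $\nabla\kappa_i\in C_c^\infty(\Omega)^3$. The numbers $\int_\Omega J\cdot\nabla\kappa_i$ are called the \emph{fluxes} of a field $J$. The fields $H_i=\nabla N(\cdot-x_i)$ are smooth and divergence-free near $\overline\Omega$. The flux $\int_\Omega H_i\cdot\nabla\kappa_j=\kappa_j(x_i)$ is $1$ for $i=j$ and $0$ otherwise.

\begin{lemma}\label{lma:potential}
Every divergence-free $J\in L^2(\Omega)^3$ with zero fluxes equals $\curl\mathcal RJ$ on $\Omega$, where $\mathcal R$ is a bounded linear map into $H^1(\R^3)^3$.
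\end{lemma}

\begin{proof}
Let $D$ be a large ball containing $\overline\Omega$, and let $\zeta\in C_c^\infty(D)$ equal $1$ near $\overline\Omega$. Given $\varphi\in C_c^\infty(\R^3)$, let $c_i$ be its average over the John domain $V_i\cap D$, and put
\[
\varphi_1=\zeta\Big(\varphi-c_0-\sum_{i\ge1}(c_i-c_0)\kappa_i\Big).
\]
The Poincar\'e inequality gives $\|\varphi_1\|_{H^1(V)}\le C\|\nabla\varphi\|_{L^2(V)}$. By Lemma \ref{lma:scalar}, $\varphi_1|_V$ has an extension $\varphi_2\in H^1(\R^3)$ with a bound of the same form.

The function $\varphi_1-\varphi_2$ vanishes almost everywhere on $V$. Quasi-every point is a Lebesgue point of this function, and $V$ has positive lower density at every point of $\overline V$. So $\varphi_1-\varphi_2$ vanishes quasi-everywhere on $\overline V=\R^3\setminus\Omega$. By \cite[Theorem 9.1.3]{AH}, such a function belongs to $H_0^1(\Omega)$. Since $J$ is divergence-free with zero fluxes,
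\[
\Big|\int_\Omega J\cdot\nabla\varphi\Big|=\Big|\int_\Omega J\cdot\nabla\varphi_2\Big|\le C\|J\|_2\,\|\nabla\varphi\|_{L^2(V)} .
\]
The Riesz representation theorem gives $J'\in L^2(V)^3$, depending linearly and boundedly on $J$, with $\int_VJ'\cdot\nabla\varphi=-\int_\Omega J\cdot\nabla\varphi$ for all $\varphi$. The field $\widetilde J=J\one_\Omega+J'\one_V$ is divergence-free in $\R^3$. Its potential $\curl(-\Delta)^{-1}\widetilde J$ lies in $L^6$ and has gradient in $L^2$. We define $\mathcal RJ$ as $\zeta$ times this potential.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume (d). We construct bounded linear operators $P_1,P_2,P_3$ with values in $H^1(\R^3)$ or $H^1(\R^3)^3$, and bounded operators $h_0,h_1,h_2$ of finite rank, such that on $\Omega$
\begin{equation}\label{eq:homotopy}
\begin{aligned}
u&=P_1\nabla u+h_0u, &&u\in H^1(\Omega),\\
A&=P_2\curl A+\nabla P_1A+h_1A, &&A\in H(\curl,\Omega),\\
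J&=P_3\dv J+\curl P_2J+h_2J, &&J\in H(\dv,\Omega).
\end{aligned}
\end{equation}

For $f\in L^2(\Omega)$, put $P_3f=-\zeta\nabla(N*(f\one_\Omega))$, with $\zeta$ as above. Then $\dv P_3f=f\one_\Omega$ near $\overline\Omega$.

For $J\in H(\dv,\Omega)$, the field $J-P_3\dv J$ is divergence-free in $\Omega$. Let $h_2J$ be the combination of the $H_i$ with the same fluxes, and put $P_2J=\mathcal R(J-P_3\dv J-h_2J)$.

For $A\in H(\curl,\Omega)$, the field $\curl A$ has zero divergence and zero fluxes. So $h_2\curl A=0$, and $A-P_2\curl A$ is curl-free in $\Omega$. Its de Rham class is determined by pairing with mollifications of the $z_k$, and thus depends continuously on $A$. Let $h_1A$ be the combination of the $A_{\ell_k}$ in this class. The remainder is the gradient of a function, which belongs to $H^1(\Omega)$ by the Poincar\'e inequality on John domains. We normalize it to have mean zero, and let $P_1A$ be its image under a fixed linear extension operator from Lemma \ref{lma:scalar}. Finally, $h_1\nabla u=0$, and we let $h_0u$ be the mean of $u$. This proves \eqref{eq:homotopy}.

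On a fixed neighbourhood of $\overline\Omega$, the values of $h_0,h_1,h_2$ are smooth and are annihilated by $\nabla,\curl,\dv$, respectively. We multiply them by a cutoff supported there and equal to $1$ near $\overline\Omega$. The right-hand sides of \eqref{eq:homotopy} then define bounded linear extension operators $\mathcal E_0,\mathcal E_1,\mathcal E_2$. Let $\mathcal E_3$ be extension by zero. Near $\overline\Omega$ we have
\begin{gather*}
\nabla\mathcal E_0u=\nabla P_1\nabla u=\mathcal E_1\nabla u,\qquad
\curl\mathcal E_1A=\curl P_2\curl A=\mathcal E_2\curl A,\\
\dv\mathcal E_2J=\dv P_3\dv J=\mathcal E_3\dv J .
\end{gather*}
Thus (d) implies (c). It also implies (a), since a John set has finitely many components. Clearly (c) implies (b), and Section \ref{sec:nec} gives the remaining implications.

Now let $\Omega$ be an arbitrary bounded domain, and let $\Omega'=\operatorname{int}\overline\Omega$. Suppose that $\Omega$ satisfies (b), and let $\varphi\in C_c^\infty(\Omega')$. The component of $\varphi$ orthogonal to $H_0^1(\Omega)$ vanishes on $V$, so it is zero by \eqref{eq:divdual}. Hence $\varphi\in H_0^1(\Omega)$, and $\varphi$ vanishes quasi-everywhere outside $\Omega$. Since $\varphi$ was arbitrary, $\Omega'\setminus\Omega$ has capacity zero.

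Whenever $\Omega'\setminus\Omega$ has capacity zero, test fields on $\Omega'$ are $H^1$-limits of test fields on $\Omega$. The two domains then have the same spaces $H(\curl)$ and $H(\dv)$. The last statement of the theorem follows by applying the equivalence of (b) and (d) to $\Omega'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cons}]
By \eqref{eq:homotopy}, we can write $A=\nabla u+\Psi$ for $A\in H(\curl,\Omega)$, and $A=\curl\Psi_1+\Psi_2$ for $A\in H(\dv,\Omega)$. Here $u,\Psi,\Psi_1,\Psi_2$ depend linearly and boundedly on $A$ in the norm of $H^1(\R^3)$. For $A\in H(\curl)\cap H_0(\dv)$ and $A\in H_0(\curl)\cap H(\dv)$, respectively, integration by parts gives
\[
\|A\|_2^2=\int_\Omega(A\cdot\Psi-u\dv A),\qquad
\|A\|_2^2=\int_\Omega(\curl A\cdot\Psi_1+A\cdot\Psi_2).
\]
By Rellich's theorem, the right-hand sides tend to zero along weakly null sequences. This proves compactness.

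The construction of \eqref{eq:homotopy} also works for an individual field in $L^p$. We use Lemma \ref{lma:scalar} with exponent $p$ on $\Omega$ and with exponent $p/(p-1)$ on $V$. In Lemma \ref{lma:potential}, the Hahn--Banach theorem replaces the Riesz theorem. Since $1<p<3$, the potentials are estimated by the Calder\'on--Zygmund and Sobolev inequalities.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:surface}]
Both complementary domains of $\Gamma$ have boundary $\Gamma$. They have finite Betti numbers by Alexander duality, and they are uniformly locally connected \cite{Wil}. So neither has two-sided points, and Theorem \ref{thm:main} gives the equivalence of (i) and (iv). An inversion centred in $\Omega$ is a diffeomorphism near $\Gamma$ that exchanges the bounded and the unbounded side. The extension property and conditions (G1), (G2) depend only on a neighbourhood of $\Gamma$, and are invariant under such maps. So (ii) is also equivalent to (iv).

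Assume (iii), and let $A\in H(\curl,V)$. Its trace $\tau_VA$, defined by integration over $V$, belongs to $H^{-1}_\Gamma(\dv)$. Choose $A'\in H(\curl,\Omega)$ with $\tau_\Omega A'=-\tau_VA$. Then $A\one_V+A'\one_\Omega\in H(\curl,\R^3)$, which proves (ii).

Assume (ii). Then (iv) holds, so $|\Gamma|=0$. Let $T\in H^{-1}_\Gamma(\dv)$. By the Fourier transform, $T$ is a bounded functional on $H(\curl,\R^3)$. Hence $T(\Psi)=\int(A\cdot\curl\Psi-A_1\cdot\Psi)$ for some $A,A_1\in L^2(\R^3)^3$. The support condition gives $\curl A=A_1$ outside $\Gamma$, so $T=\tau_\Omega A+\tau_VA$. If $\widetilde A$ extends $A|_V$, then $\tau_\Omega\widetilde A+\tau_VA=0$. Thus $T=\tau_\Omega(A-\widetilde A)$, and (iii) holds.
\end{proof}

\section{Sharpness of the dimension bound}\label{sec:sharp}

Balls have two-sided dimension zero. To obtain every value in $(0,1)$, we use a spatial version of the example in \cite{Tak}; related examples appear in \cite{GRT}.

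For $0<\lambda<1/2$, let $\mathcal C_\lambda\subset[0,1]$ be the central Cantor set with contraction ratio $\lambda$, placed on the first coordinate axis. Writing $x=(x',x_3)$, define
\[
K_\lambda=\{x:|x'|\le2,\ |x_3|\le\dist(x',\mathcal C_\lambda)\},\qquad\Omega_\lambda=B(0,10)\setminus K_\lambda .
\]
The boundary is locally Lipschitz away from $\mathcal C_\lambda$. Near $\mathcal C_\lambda$, the domain is the disjoint union of the two Lipschitz epigraphs $\{\pm x_3>\dist(x',\mathcal C_\lambda)\}$. So it is John, and every point of $\mathcal C_\lambda$ is two-sided. A small ball $B(x,r)$ meets both epigraphs only if $\dist(x,\mathcal C_\lambda)\le Cr$. Thus, for $R\ge Cr$, the set $\mathcal T_{\Omega_\lambda}(r,R)$ lies between $\mathcal C_\lambda$ and its $Cr$-neighbourhood, and
\[
d(\Omega_\lambda)=\frac{\log2}{\log(1/\lambda)} .
\]

From a point of $\operatorname{int}K_\lambda$ near $\mathcal C_\lambda$, we get a John curve by moving vertically to the plane $x_3=0$ and then perpendicularly away from the first axis. Next, consider two points of $\operatorname{int}K_\lambda$ in a ball $B(x,r)$. If $r$ is small compared with $\dist(x,\mathcal C_\lambda)$, they are joined in $\operatorname{int}K_\lambda\cap B(x,Cr)$, since the boundary is Lipschitz at that scale. Otherwise we follow the curves just described for length $Cr$. If necessary, we then cross the axis through a point outside $\mathcal C_\lambda$ within distance $Cr$ of $x$. So $\mathcal T_V(r,R)$ is empty for $R\ge Cr$. Finally, $K_\lambda$ is contractible, so $b_1(\Omega_\lambda)=0$ by Alexander duality.

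By Theorem \ref{thm:main}, the whole complex \eqref{eq:complex} extends from $\Omega_\lambda$. Its two-sided points can have any Hausdorff dimension in $(0,1)$. In particular, $\Omega_\lambda$ is not uniform.

Conversely, remove from a ball two small closed cubes that meet only at a vertex and are reflections of each other in that vertex. The remaining domain is uniform, so it is a $W^{1,p}$-extension domain for every $p$ by \cite{Jones}. The vertex is two-sided for its exterior. By Theorem \ref{thm:main}, it is not an $H(\curl)$-extension domain.

\end{document}
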